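\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\red}{red}

\newtheorem{defn}{Definition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{algor}[defn]{Algorithm}

\title{Feasible sign conditions in bit complexity\\ subquadratic in the B\'ezout number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a probabilistic algorithm that lists all feasible sign conditions over $m$ arbitrary polynomials in $n$ variables, of degree at most $d$ and with integer coefficients of $\tau$ bits, in $(2n)^{O(n)}m^{n+O(1)}(d^n\tau)^{3/2+\eps}$ bit operations, for any fixed $\eps>0$. Strict inequalities are allowed and no regularity is assumed. The previous explicit bounds for general $n$ are cubic in the B\'ezout number $d^n$ and require smoothness. Our exponent is smaller even than that of the size of the parametrizations on which they rely. The method also counts the nonsingular real solutions of any square system.
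\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_m\in\Z[x_1,\dots,x_n]$ have degrees at most $d$ and coefficients of at most $\tau$ bits. A vector $\sigma\in\{<,=,>\}^m$ is a \emph{feasible sign condition} over these polynomials when some $x\in\R^n$ satisfies $f_i(x)\,\sigma_i\,0$ for all $i$. The list of these vectors decides every existential sentence built on $f_1,\dots,f_m$.

The problem is decidable by the work of Tarski \cite{Tarski}, and Collins \cite{Collins} solved it in doubly exponential time. The critical point method \cite{GV,Renegar,BPR96} brought the cost down to $m^{n+1}d^{O(n)}$ arithmetic operations. Since the number of feasible sign conditions can have order $(md)^n$ for fixed $n$, what remains is to determine the constant in the exponent of $d$.

Explicit constants have come from probabilistic algorithms based on polar varieties \cite{BGHM,SS}. Jeronimo, Perrucci and Sabia \cite{JPS} compute sample points with about $d^{2n}L$ arithmetic operations, up to combinatorial factors, where $L$ is the cost of evaluating the input. They obtain all feasible sign conditions for regular families and the closed ones for arbitrary families, and they leave open the extension of their method to the general case. In the bit model, the known bounds for dense input are essentially cubic in $d^n$. They concern smooth complete intersections \cite{EGS,EGGSS} and complements of smooth hypersurfaces \cite{BGS}. All these algorithms compute geometric resolutions, that is, univariate parametrizations with about $d^n$ coefficients of about $d^n$ bits. For generic or bivariate systems, a geometric resolution can be found in time almost linear in this size \cite{HL,MS}. Its size, however, keeps this approach from going below $d^{2n}$.

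In this paper we go below $d^{2n}$, in the bit model and for arbitrary polynomials.

The algorithm works as follows. A deformation in one parameter reduces the problem to counting real branches of curves. The branches are counted through the simple real solutions of zero-dimensional systems, each with $D\approx d^n$ complex solutions. Put $N\approx D\tau$. One solution may need about $N$ bits of precision before it can be told from its conjugate. But all the solutions together need only $O(N)$ bits, because the product of their Jacobians is a nonzero integer. Our main tool is an arithmetic that exploits this without locating the solutions. A single vector of $O(N)$ bits holds one number for each solution, to the precision which that solution needs, and such vectors can be added, multiplied and divided in almost linear time. With $O(\sqrt N)$ of these operations we treat the solutions that need at most $\sqrt N$ bits. There are only $O(\sqrt N)$ other solutions, and we find them from the first $O(\sqrt N)$ coefficients of a characteristic polynomial.

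Our main results are the following (see Theorems \ref{main} and \ref{square}).

\medskip
\noindent\textbf{Theorem } \emph{For every $\eps>0$ there are a constant $c$ and probabilistic algorithms, correct with probability at least $3/4$ on every input, for these tasks:
\begin{itemize}
\item Given arbitrary $f_1,\dots,f_m$ as above, list all feasible sign conditions over them within $(2n)^{cn}\,m^{n+c}\,(d^n\tau)^{3/2+\eps}$ bit operations.
\item If $m=n$, count the nonsingular real solutions of $f_1=\dots=f_n=0$ within $(2n)^{cn}(d^n\tau)^{3/2+\eps}$ bit operations.
\end{itemize}
In both bounds, $(d^n\tau)^{3/2+\eps}$ may be replaced by $(d^{2n}\tau)^{1+\eps}$.}
\medskip

Thus, for fixed $n$ and $m$, the cost is the power $3/2+\eps$ of the dense input size. For growing $n$, the factor $(2n)^{cn}$ is negligible once $d$ exceeds a suitable power of $n$; we claim no improvement for constant $d$. The algorithms do not return sample points, and we make no claim about their practical performance.

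Several ingredients come from earlier work. Amortized separation bounds are classical; see \cite{EMT}. We use Montgomery's reduction \cite{Mont} as a rounding procedure, and combine it with the modular composition of Kedlaya and Umans \cite{KU}. Our computation of traces is an arithmetic analogue of Villard's bivariate elimination \cite{Villard}, and is related to high-order lifting \cite{Stor}. The small size of an integral function multiplied by the Jacobian is used, in one variable, in \cite{BHKS}. Newton's iteration for the sign function appears in \cite{Roberts}, and branches are counted by topological degrees in \cite{Szaf}. Deformations to systems with pure powers as leading terms are standard \cite{Renegar,BPR96}; a coercive minimum is used to obtain a finite critical algebra in \cite{Meiburg}. To our knowledge, the division with varying precision (Proposition \ref{division}) and its application to real solving are new.

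Section \ref{prelim} fixes the model and a class of zero-dimensional systems. Section \ref{general} develops the arithmetic on their solutions, and Section \ref{regular} determines signs at their simple real solutions. Arbitrary polynomials are treated in Section \ref{arbitrary}. The last section deals with square systems and with a fixed number of variables.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

Logarithms are to the base $2$. The \emph{norm} $|f|_1$ of a polynomial is the sum of the absolute values of its coefficients. In $n^{O(1)}$ and $n^{O(n)}$, the base stands for $\max\{n,2\}$.

We fix an integer $e\ge2$ and use variables $s$ and $z=(z_1,\dots,z_{n+1})=(x_1,\dots,x_n,y)$. Each $x_i$ has \emph{weight} $1$ and $y$ has weight $e$. The weight of a polynomial in $s,z$ is the largest weight of a monomial in $z$ occurring in it. We put $e_1=\dots=e_n=e$ and $e_{n+1}=1$, so that every $z_i^{e_i}$ has weight $e$. Finally,
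$$k_0=16(n+1),\qquad k=2k_0+1.$$

\subsection{Algorithms and complexity}

We count bit operations on a random access machine with a source of random bits. Polynomials are in dense form. An algorithm is stopped if it exceeds its time bound.

We use freely the softly linear algorithms in \cite{vzG} for integers and univariate polynomials. These include products, gcds, Chinese remaindering, evaluation, interpolation, rational reconstruction, minimal recurrences and exponentials of power series. We also use the transposition principle \cite{BLS}: a linear straight-line program yields one of the same order of size for the transposed map. Two further tools are needed.

\begin{theorem}[Pan \cite{Pan}; see {\cite[Theorem 2]{MSW}}]\label{pan}
Let $\chi\in\C[T]$ have degree $K$, leading coefficient $\chi_K$, and all its roots in the closed unit disc. Let $b\ge K\log K$. From an approximation of $\chi$ with relative error $2^{-O(b)}$, one can compute dyadic $\theta_1,\dots,\theta_K\in\C$ with
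$|\chi-\chi_K\prod_i(T-\theta_i)|_1\le2^{-b}|\chi|_1$
in $Kb\,(\log Kb)^{O(1)}$ bit operations.
\end{theorem}

Call a subset of $\R^l$ \emph{thin} if it has empty interior and is defined by a prenex formula with at most three quantifier blocks, $O(n)$ variables, and $O(n)$ polynomials of degree $O(ne)$.

\begin{lemma}\label{thin}
A random point of $\{1,\dots,R\}^l$ lies in a given thin set with probability at most $e^{n^{O(1)}}/R$.
\end{lemma}

\begin{proof}
By quantifier elimination \cite{BPR96}, the set has a quantifier-free description in which the number and the degrees of the polynomials are at most $e^{n^{O(1)}}$. Having no interior, it lies in the zero set of the product of the nonzero ones. Apply the Schwartz--Zippel lemma.
\end{proof}

\subsection{Monic systems}

Let $\cR\subset\Z[s,z]$ be the ring spanned by the monomials $s^lz^\alpha$ such that $z^\alpha$ has weight at most $le$. The \emph{level} of an element of $\cR$ is its degree in $s$.

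\begin{defn}
A \emph{monic system} is a list $F=(F_0,\dots,F_{n+1})$ in $\cR$ such that $F_0-s^k$ has level less than $k$ and, for $i\ge1$, $F_i-s^7(z_i^{7e_i}-a_i)$ has level less than $7$ for some $a_i\in\Z$.
\end{defn}

Substitute $s=X_0^e$, $x_i=X_i/X_0$ and $y=X_{n+1}/X_0^e$. Give $X_0,\dots,X_n$ weight $1$ and $X_{n+1}$ weight $e$, and grade $\Z[X]$ by the weight modulo $e$. Then $\cR$ is the part of degree zero of $\Z[X]$, and $\cO=\cR/(F)$ is the part of degree zero of $\Z[X]/(F)$. By Kronecker's substitution in $s,z$, graded elements of weight at most $le$ can be handled as univariate polynomials of degree less than
\begin{equation}\label{kron}
(l+1)^2(le+1)^n.
\end{equation}

Put $J_0=\det(\partial F/\partial X)$ and $J=X_0^{n+1}J_0\in\cR$. The map $X\mapsto(s,z)$ is an unramified covering of degree $e$ of $\{s\ne0\}$. Hence a solution $\zeta=(s,z)\in\C^{n+2}$ of $F=0$ has $J(\zeta)\ne0$ exactly when it is nonsingular and $s\ne0$. We call such solutions \emph{simple}. For a function $a$ on a finite set, $\Tr(a)$ and $\Nm(a)$ denote the sum and the product of its values.

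Part (b) of the next lemma is a form of the classical residue duality (cf.~\cite{CDS}).

\begin{lemma}\label{structure}
Let $F$ be a monic system with $|F_i|_1\le2^\tau$.
\begin{enumerate}
\item[(a)] $\cO$ is a free $\Z$-module of rank $D=7^{n+1}ke^n$, with a basis $\cM\ni1$ of monomials of level $O(n)$. The normal form of a graded element of weight at most $le$ is obtained with $O(n^2l)$ sums and products of weight at most $le$. If $g\in\cR$ has level $O(n)$, its values at the solutions of $F=0$ are algebraic integers of modulus at most $|g|_1\,2^{n^{O(1)}\tau}$.
\item[(b)] For any set $Z$ of simple solutions, $\C^Z$ is a direct factor of $\cO\otimes\C$. There are elements $\mu^*\in\cR$ $(\mu\in\cM)$ of level $O(n)$, with $\log|\mu^*|_1\le n^{O(1)}(\tau+\log e)$, such that in $\cO\otimes\C$
\begin{equation}\label{dual}
Ja=\sum_{\mu\in\cM}\Tr(a\mu^*)\,\mu\qquad\hbox{for all }a\in\C^Z.
\end{equation}
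Moreover, $e\Tr(a)$ is the coefficient of a fixed monomial in the normal form of $J_0a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Define a modified weight by lowering the weight of $X_0$ to $1-1/(2k)$. Put $d_0=ke$, and $d_i=7e_i$ for $i\ge1$. Then $F_i$ is $X_i^{d_i}$ plus terms whose modified weight is smaller by at least $e/k$. The leading terms are monic and pairwise coprime, so the monomials with exponents $\alpha_i<d_i$ form a basis of $\Z[X]/(F)$. Let $\cM$ consist of those of degree zero.

One round of reduction replaces a factor $X_i^{d_i}$ by $X_i^{d_i}-F_i$ in every monomial outside the basis. It takes $O(n)$ sums and products, does not raise the weight, and multiplies the norm by at most $2^\tau$. At most $kl+1$ rounds are needed. The values of $g$ are eigenvalues of the integer matrix of multiplication by $g$ on $\cO$, and we have just bounded the columns of this matrix.

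(b) At a zero $X'$ of $F$ lying over a simple solution, the local factor of $\C[X]/(F)$ is $\C$. Let $1_{X'}$ be its idempotent. Summing these idempotents over the fibres of the covering gives the first claim.

Write $F_i(X)-F_i(X')=\sum_jF_{ij}(X,X')(X_j-X_j')$ by divided differences, and let $\Delta=\det(F_{ij})$. It has weight $O(ne)$ and norm at most $(n+2)!\,(ke2^\tau)^{n+2}$. At a zero $X'$ as above, Cramer's rule gives $(X_j-X_j')\Delta(X,X')\in(F)$, and $\Delta(X',X')=J_0(X')$. Therefore
$$\Delta(X,X')=J_0\cdot1_{X'}\quad\hbox{in }\C[X]/(F).$$
For $\mu\in\cM$, let $\Delta_\mu(X')$ be the coefficient of $\mu$ in the normal form of $\Delta$ with respect to $X$. It is graded of degree $-(n+1)$, so $\mu^*=eX_0^{n+1}\Delta_\mu(X)$ lies in $\cR$. Multiply the displayed identity by $a(X')(X_0')^{n+1}$ and sum over the zeros above $Z$. This gives (\ref{dual}).

Finally, $\Delta$ is $\prod_iX_i^{d_i-1}$ plus terms of smaller modified weight in $X$. So this monomial has coefficient $1$ in the normal form of each $J_0\cdot1_{X'}$, which proves the last claim.
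\end{proof}

\section{General approach}\label{general}

In this section and the next we fix a monic system $F$ and elements $g_1,\dots,g_M\in\cR$ of level $O(n)$, with $M\ge1$. All of them have norm at most $2^\tau$. Put
$$v=Jg_1\cdots g_M,\qquad Z=\{\zeta\in\C^{n+2}\mid F(\zeta)=0,\ v(\zeta)\ne0\}.$$
Then $\#Z\le D$, and $v$ is nilpotent in the factor of $\cO\otimes\C$ complementary to $\C^Z$.

Fix a small $\eta>0$ and a sufficiently large constant $C=C(\eta)$, and put
$$\delta=\lceil D^{\eta/n}\rceil,\qquad h=\lceil Cn^CM\delta(\tau+\log e)\rceil,\qquad N=Dh,\qquad B=2^{2h}.$$
By Lemma \ref{structure}, $2^h$ bounds $D$ and the values on $Z$ of every $\mu$, every $\mu^*$ and every subproduct of $Jg_1\cdots g_M$. The notation $O^*$ hides a factor
$$M^{O(1)}N^{O(\eta)}(\log N)^{O(n)}.$$
The constant in $O(\eta)$ is absolute; the other implied constants may depend on $\eta$. Since $n\le\log N$, this factor absorbs $n^{O(n)}$ and $\delta^{O(n)}$.

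\subsection{Integral functions}

Let $\Lambda$ be the ring of functions on $Z$ that take algebraic integer values and commute with the Galois action. It contains the restrictions of the elements of $\cR$, and $\Tr$ and $\Nm$ map it to $\Z$. Write $\|a\|=\max_Z|a|$. Inequalities between functions are meant pointwise.

We call $a\in\Lambda$ \emph{short} if $\|a\|\le2^{O(h)}$, with a known bound. If $a$ is short and has no zeros, then
\begin{equation}\label{norm}
1\le|\Nm(a)|\le2^{O(N)}\qquad\hbox{and}\qquad|a|\ge2^{-O(N)}.
\end{equation}
We encode $a\in\Lambda$ by the coordinates of $Ja$. By (\ref{dual}) they are integers bounded by $B\|a\|$, so a short element takes $O(N)$ bits.

A prime $p$ is \emph{good for $a$} if it does not divide $\Nm(va)$. Each subroutine draws a new random prime in $[N^{cn},2N^{cn}]$, with $c$ a large constant. Then $\log p=O(h)$, and by (\ref{norm}) the prime is good for a given short element without zeros with high probability. Here and below this means that the probability of failure is below any prescribed power of $1/N$. There will be $N^{O(1)}$ subroutine calls in all. The letter $Q$ denotes a power of $p$ with $\log Q\le N^{O(1)}$.

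By Lemma \ref{structure} and (\ref{kron}), a product in $\cO/Q$ costs $O^*(D\log Q)$. The next lemma adapts the method of \cite{KU}.

\begin{lemma}\label{ku}
Let $u_0,\dots,u_{\kappa-1}\in\cO/Q$ with $\kappa=O(n)$, and let $\alpha$ range over $\{0,\dots,\delta-1\}^\kappa$. Within $O^*((D+\delta^\kappa)\log Q)$ operations one can compute $\sum_\alpha c_\alpha u^\alpha$ for given $c_\alpha\in\Z/Q$. Within the same bound one can compute all the values $\phi(u^\alpha)$ of a given linear form $\phi$ on $\cO/Q$.
\end{lemma}

\begin{proof}
First consider $L=O^*(D)$ points $\gamma_i\in(\Z/Q)^\kappa$. We claim that the matrix $(\gamma_i^\alpha)$, and its transpose, can be applied to a vector within the stated bound.

Lift the points and the vector to integers in $[0,Q)$. The results then have $O(\kappa\delta\log Q)$ bits, so by Chinese remaindering it suffices to work modulo the primes up to a bound of that order. Repeat this reduction once for each of these primes. We are left with $O^*(\log Q)$ problems modulo primes $\pi\le\delta(\log N)^{O(1)}$. The grid $\mathbb F_\pi^\kappa$ has $O^*(\delta^\kappa)$ points. To apply the matrix, evaluate the polynomial on the whole grid, one variable at a time, and look up the points $\gamma_i$. To apply the transpose, add each entry of the vector to the cell of its point, and then apply the transposed one-variable maps. This proves the claim.

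Before reduction modulo $F$, the sum $\sum c_\alpha u^\alpha$ has level $O(n\kappa\delta)$. By (\ref{kron}), Kronecker's substitution turns it into a univariate polynomial of degree less than $L=O^*(D)$, and $L<p$. Evaluate the images of the $u_l$ at $0,\dots,L-1$, apply the claim, interpolate, and take the normal form. This proves the first assertion. The last three steps are linear in $(c_\alpha)$, and their transposes, in reverse order, prove the second.
\end{proof}

When a range of $O(D)$ indices is written in base $\delta$, the number of digits is $O(n)$ and the number of digit strings is $O(\delta D)$. This is how the lemma will be applied.

\begin{lemma}\label{modular}
If $p\nmid\Nm(v)$, then $\Lambda/Q$ is a direct factor of $\cO/Q$. Its identity, and products, traces and inverses of units in it, can be computed with high probability within $O^*(D\log Q)$ operations. If $Q>2B\|a\|$, the same bound holds for passing between the encoding of $a\in\Lambda$ and its residue modulo $Q$.
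\end{lemma}

\begin{proof}
The characteristic polynomial of $v$ on $\cO$ is $T^{D-\#Z}\chi(T)$ with $\chi(0)=\pm\Nm(v)$. So the localization $\cO_{(p)}$ is the product of a ring in which $v$ is nilpotent and a ring $\cO'\subset\Lambda_{(p)}$ in which $v$ is a unit. Now $J$ is a unit of $\cO'$, and $J\Lambda\subset\cO'$ by (\ref{dual}). Hence $\cO'=\Lambda_{(p)}$.

Let $u\in\cO/p$. As in \cite{Shoup}, its minimal polynomial is, with probability at least $1-D/p$, that of the sequence $\phi(u^j)$, $j<2D$, for a random linear form $\phi$. Lemma \ref{ku} with $u_l=u^{\delta^l}$ computes this sequence. Write the minimal polynomial as $T^iq(T)$ with $q(0)\ne0$, and find $r(T)$ with $r\equiv0\bmod T^i$ and $Tr\equiv1\bmod q$. Lemma \ref{ku} computes $r(u)$. For $u=v$, the product $vr(v)$ is the identity of $\Lambda/p$. For a unit $u$ of $\Lambda/p$, $r(u)$ is its inverse. Newton's iteration lifts idempotents and inverses to $\cO/Q$.

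Traces are given by Lemma \ref{structure}(b). The conversions are a division or a multiplication by $J$, followed in the second case by lifting the coordinates to $(-Q/2,Q/2)$.
\end{proof}

By transposition, we also get the coordinates of any form $u\mapsto\Tr(u_0u)$ within this bound. We can compute $\#Z=\Tr(1)$, and from now on we assume $Z\ne\emptyset$.

\subsection{Traces and quotients}

Let $V\in\Lambda$, let $p$ be good for $V$, and let $P$ be a power of $p$. For $a\in\Lambda$, lift the coordinates of $a/V\in\Lambda/P\subset\cO/P$ to $[0,P)$. This gives $\beta\in\Lambda$ with $\|\beta\|\le PB$. Montgomery's reduction is $\red_{V,P}(a)=(a-V\beta)/P\in\Lambda$. It satisfies
\begin{equation}\label{mont}
|\red_{V,P}(a)-a/P|\le B\,|V|.
\end{equation}
So it rounds $a/P$ to an integral function, with an error that is small wherever $V$ is small.

We need to round numbers with very long denominators in the same way. Suppose $\|V\|\le2^{h'}$, with $h\le h'\le N^{O(1)}$, and let $P$ be the least power of $p$ with $P\ge12\cdot2^{h'}B$. Say that $A\in\Lambda$ \emph{represents} $\lambda\in\Z[1/p]$ \emph{with size} $S$ if
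$$A=\lambda+V\beta,\qquad\beta\in\Lambda[1/p],\qquad\|\beta\|\le S.$$

\begin{lemma}\label{powers}
Let $\kappa=O(n)$. Within $O^*(Dh')$ operations one can compute $u_0,\dots,u_{\kappa-1}\in\Lambda$ with the following property. If $j=\sum_{l<\kappa}j_l\delta^l$ with $0\le j_l<\delta$, then $A_j=\prod_lu_l^{j_l}$ represents $P^{-j}$ with size $P^{\kappa\delta}$.
\end{lemma}

\begin{proof}
Suppose $A,A'$ represent $\lambda,\lambda'\in[0,1]$ with sizes $S,S'\ge1$. Then $AA'$ represents $\lambda\lambda'$ with size $3\cdot2^{h'}SS'$. If $S=S'=2B$, it follows that $\red_{V,P}(AA')$ represents $\lambda\lambda'/P$ with size $2B$.

Thus representatives of $P^{-i}$ and $P^{-j}$ of size $2B$ yield one of $P^{-(i+j+1)}$ of size $2B$, at cost $O^*(Dh')$. Starting from $1$ and following an addition chain for $j+1$, we reach $P^{-j}$ in $O(\log(j+1))$ steps. Let $u_l$ be the representative of $P^{-\delta^l}$ so obtained. Each $A_j$ is a product of at most $\kappa\delta$ of these, so its size is at most $(6\cdot2^{h'}B)^{\kappa\delta}\le P^{\kappa\delta}$.
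\end{proof}

\begin{proposition}\label{traces}
Let $a,b$ be short, with $a$ without zeros. Let $p$ be good for $a$, and let $1\le K=O(D)$. The numbers $\Tr(ba^{-i})$, $1\le i\le K$, can be computed modulo any given power of $p$ of $O(N)$ bits within $O^*(KN)$ operations. In particular, the rational number $\Tr(b/a)$ can be computed exactly within $O^*(N)$ operations.
\end{proposition}

\begin{proof}
Apply Lemma \ref{powers} to $V=a^K$, with $h'=\Theta(Kh)$. It suffices to work modulo $P^L$ for some $L\ge1$ with $KL=O(D)$. Write $A_j=P^{-j}+V\beta_j$, and for $0\le i<K$ and $0\le j\le L$ put
$$t_{ij}=\Tr(ba^iA_j/V)=P^{-j}t_{i0}+\Tr(ba^i\beta_j).$$
The required numbers are the $t_{i0}$. The difference
$$c_{ij}=t_{ij}-Pt_{i,j+1}=\Tr\big(ba^i(\beta_j-P\beta_{j+1})\big)$$
lies in $\Z_{(p)}\cap\Z[1/p]=\Z$, and it has $O(\kappa\delta Kh)$ bits. It is therefore determined by the $t_{ij}$ modulo some $Q$ with $\log Q=O(\kappa\delta Kh)$.

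All these residues are given by one application of Lemma \ref{ku}, to the form $u\mapsto\Tr(bu/V)$ and the elements $a^{\delta^l}$ together with the $u_l$. The cost is $O^*(DKh)$. Finally, $t_{i0}\equiv\sum_{j<L}c_{ij}P^j\bmod P^L$.

The last claim follows by rational reconstruction, since $\Nm(a)$ and $\Nm(a)\Tr(b/a)$ are integers of $O(N)$ bits.
\end{proof}

The following proposition is the main tool of the paper. The error in it can be as small as $2^{-\Omega(N)}$ at some points, although the entire result has only $O(N)$ bits.

\begin{proposition}\label{division}
Let $a,b,u$ be short, with $a$ and $u$ without zeros, and suppose $\|b/a\|\le2^{O(h)}$. Within $O^*(N)$ operations one can compute, with high probability, a short $r\in\Lambda$ such that
$$|r-b/a|\le2B\,|u|.$$
\end{proposition}

\begin{proof}
{\sc First step: a denominator.} Let $q$ be the least common denominator of the numbers $\Tr(\mu/(aJ))$, $\mu\in\cM$. It divides $\Nm(aJ)$, so it has $O(N)$ bits. Each $\mu^*$ is an integer combination of $\cM$ in $\cO$. So (\ref{dual}), applied to $q/(aJ)$, shows that $q/a\in\Lambda$.

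Let $b'$ be the sum of a random subset of $\cM$. For each prime factor of $q$, the denominator of $\Tr(b'/(aJ))$ contains it to the same power as $q$ does, with probability at least $1/2$. Hence, with high probability, $q$ is the least common multiple of $O(\log N)$ such denominators. We compute them by Proposition \ref{traces}.

\smallskip
{\sc Second step: rounding a multiple of $q$.} Take $p$ good for $V=au$, and take $P$ as above with $h'=O(h)$. By (\ref{norm}), we can choose $L=O(D)$ such that $qP^{-L}\|b/a\|\le|u|/2$ on $Z$. Apply Lemma \ref{powers}, with the least $\kappa$ such that $\delta^\kappa>L$. Choose a power $P'$ of $p$, with $O(\kappa\delta h)$ bits, such that $P'\ge2\|b\|LP^{\kappa\delta+1}$. Put
$$\lambda=q\,\lfloor P'P^L/q\rfloor\,P^{-L}=\sum_{j=0}^L\lambda_jP^{-j},$$
where the $\lambda_j$ are integers and $0\le\lambda_j<P$ for $j\ge1$. Then $|\lambda-P'|\le qP^{-L}$. Since $A_0=1$, the element $A=\sum_j\lambda_jA_j$ satisfies
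$$A=\lambda+au\beta,\qquad\beta\in\Lambda[1/p],\qquad\|\beta\|\le LP^{\kappa\delta+1}.$$
By the first step, $A/a=\lambda/a+u\beta$ lies in $\Lambda[1/p]$. It also lies in $\Lambda_{(p)}$, because $p$ is good for $a$. Therefore $r'=bA/a$ belongs to $\Lambda$, and
$$\Big|\frac{r'}{P'}-\frac ba\Big|\le\frac{|\lambda-P'|}{P'}\,\Big|\frac ba\Big|+\frac{|b\beta|}{P'}\,|u|\le|u|.$$

{\sc Third step: shortening.} Let $r=\red_{u,P'}(r')$. By (\ref{mont}) it satisfies the required inequality, and so it is short. To find it modulo $Q$, with $\log Q=O(h)$, we only need $A$ modulo $P'Q$. Lemma \ref{ku} gives this residue within $O^*(N)$ operations.
\end{proof}

\subsection{A measure of precision}

We now construct one function that measures the precision needed at each point of $Z$.

\begin{lemma}\label{omega}
With high probability, one can compute within $O^*(N)$ operations a short $w\in\Lambda$ and an integer $t=O(h)$ such that $\omega=2^{-t}w$ satisfies:
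\begin{enumerate}
\item[(i)] $0<|\omega|\le2^{-h}$, and $|\omega|\le|g_j|\le|\omega|^{-1}$ for every $j$;
\item[(ii)] $|\omega(\zeta)-\omega(\zeta')|\ge4|\omega(\zeta)|^2$ for distinct $\zeta,\zeta'\in Z$;
\item[(iii)] $\prod_{\zeta\in Z}|\omega(\zeta)|\ge2^{-tD}$.
\end{enumerate}
In particular, $|\im\omega|\ge2|\omega|^2$ at the nonreal points of $Z$.
\end{lemma}

\begin{proof}
Let $w=v\sum_\mu c_\mu\mu$, with random $c_\mu\in\{1,\dots,2^{3h}\}$. For $\zeta\ne\zeta'$ put $\Gamma=\max_\mu|(v\mu)(\zeta)-(v\mu)(\zeta')|$. Apply (\ref{dual}) to the indicator function of $\zeta$, multiply by $v$, and subtract the values at $\zeta$ and $\zeta'$. This gives $|(vJ)(\zeta)|\le B\Gamma$.

Take $\mu$ attaining the maximum and fix the other coefficients. At most one value of $c_\mu$ gives $|w(\zeta)-w(\zeta')|<\Gamma/2$. In the same way, at most one value of the coefficient of $1$ gives $w(\zeta)=0$. So none of these events occurs, except with probability at most $D^22^{-3h}\le2^{-h}$.

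Each of $|v|$, $|J|$ and $|g_j|$ is at least $2^{-O(h)}|w|$. Hence $|w(\zeta)-w(\zeta')|\ge2^{-O(h)}|w(\zeta)|^2$, and (i) and (ii) hold when $t$ is a large enough multiple of $h$. Item (iii) says that $|\Nm(w)|\ge1$. For the last claim, take $\zeta'=\bar\zeta$.
\end{proof}

\section{Regular intersections}\label{regular}

The \emph{sign vector} of a real point of $Z$ is the vector of the signs of $g_1,\dots,g_M$ at it. We will list these vectors with their multiplicities. The points where $\omega$ is small and those where it is large are treated separately.

\subsection{Small points}

\begin{proposition}\label{small}
If $h\ge D$, the sign vectors of all real points of $Z$ can be listed within $O^*(DN)$ operations. If $h<D$, then within $O^*(N^{3/2})$ operations one can find a power of two $\rho$, with $2^{-O(\sqrt N)}\le\rho\le1/2$, such that $|\omega|$ takes no value in $[\rho/4,4\rho]$, and list the sign vectors of the real points with $|\omega|<\rho$.
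\end{proposition}

\begin{proof}
Put $\omega_0=\omega$ and $\omega_j=\omega+g_j\omega^4$ for $1\le j\le M$. Each $2^{4t}\omega_j$ is a short element of $\Lambda$. By Lemma \ref{omega},
\begin{equation}\label{perturb}
|\omega|^5\le|\omega_j-\omega|\le|\omega|^3\quad(j\ge1),\qquad
|\omega_j(\zeta)-\omega_j(\zeta')|\ge2|\omega(\zeta)|^2\quad(\zeta\ne\zeta').
\end{equation}
Let $\gamma=2^{-7tD}$, so that $\gamma\le|\omega|^7$ on $Z$. Fix $j$ and consider
$$\chi(T)=\prod_{\zeta\in Z}\Big(1-\frac T{\omega_j(\zeta)}\Big)=\exp\Big(-\sum_{i\ge1}\Tr(\omega_j^{-i})\frac{T^i}i\Big).$$
Its coefficients are fractions of $O(N)$ bits, and we know an integer $R=2^{O(N)}$ with $|\chi|_1\le R$. By Proposition \ref{traces} and rational reconstruction, for $K=O(D)$ we can compute $\chi\bmod T^K$ within $O^*(KN)$ operations.

The discs of radius $\gamma$ around the roots of $\chi$ are disjoint. Let $T$ lie outside their interiors. In $\chi(T)$, the factor of the nearest root has modulus at least $\gamma$. By (\ref{perturb}), the factor of any other $\zeta$ has modulus at least $|\omega(\zeta)|^2$. Hence
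\begin{equation}\label{lower}
|\chi(T)|\ge2^{-9tD}.
\end{equation}

Suppose $h<D$. By Lemma \ref{omega}(iii), we can choose an integer $\Pi=\Theta(\sqrt N)$ such that at most $\Pi/10$ points have $|\omega|\le2^{1-\Pi}$. Let
$$\tilde\chi=(\chi\bmod T^K)+RT^K.$$
Its roots lie in the closed unit disc. On the disc $U=\{|T|\le2^{2-\Pi}\}$ we have $|\chi-\tilde\chi|\le2R\,2^{(2-\Pi)K}$. This is at most $2^{-9tD-2}$ for a suitable $K=O(\sqrt N)=O(D)$. Theorem \ref{pan}, with $b=O(N)$, gives $\hat\chi=R\prod_i(T-\theta_i)$ with $|\hat\chi-\tilde\chi|_1\le2^{-9tD-2}$.

By (\ref{lower}), every $\theta_i\in U$ lies in one of the discs of radius $\gamma$. By Rouch\'e's theorem, each of these discs that is contained in $U$ contains exactly one $\theta_i$.

For $j=0$, at most $\Pi/10$ of the $\theta_i$ have modulus at most $2^{-\Pi}$. So for some integer $0\le l\le\Pi/10$, with $\rho=2^{-\Pi-6l-3}$, no $|\theta_i|$ lies in $(\rho/8,8\rho]$. Then $|\omega|$ avoids $[\rho/4,4\rho]$. For every $j$, the $\theta_i$ of modulus less than $\rho$ now correspond bijectively to the points with $|\omega|<\rho$, and they approximate the values of $\omega_j$ there within $\gamma$.

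If $h\ge D$, we compute all of $\chi$ and apply Theorem \ref{pan} to it directly. The same argument gives approximations within $\gamma$ at all points of $Z$, at cost $O^*(DN)$.

By (\ref{perturb}), a point is real exactly when its approximation has $|\im\theta_i|\le\gamma$. Also by (\ref{perturb}) and Lemma \ref{omega}(ii), sorting these approximations by real part orders the real points in the same way for every $j$. So we can match the $M+1$ lists. The sign of $g_j$ is that of $\omega_j-\omega$, and the approximations determine it because $|\omega|^5>2\gamma$.
\end{proof}

\subsection{Large points}

Assume $h<D$. Call a point of $Z$ \emph{large} if $|\omega|>\rho$ there, and \emph{small} otherwise. We will compute at all points at once, without locating any of them.

Let $\ii=\sqrt{-1}$. A function $a_1+\ii a_2$ is called short if its \emph{components} $a_1,a_2\in\Lambda$ are short. Put $\Omega=4B\,2^{8t}w^7$. A \emph{word} is a function $(r_1+\ii r_2)/\Omega$ with $r_1,r_2\in\Lambda$ and
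$$\|r_1\|,\|r_2\|\le4B\,2^{15t}+2B\,2^{15t}.$$
This bound is fixed, so words do not grow during a computation.

\begin{lemma}\label{round}
Let $\varphi=b/a$, with $a,b\in\Lambda[\ii]$ short and $a$ without zeros, and suppose $|\varphi|\le|\omega|^{-7}$. Within $O^*(N)$ operations one can compute a word $\tilde\varphi$ with $|\tilde\varphi-\varphi|\le|\omega|^8$. We call it a \emph{rounding} of $\varphi$.
\end{lemma}

\begin{proof}
If $a=a_1+\ii a_2$, then $(a_1-\ii a_2)(\zeta)=\overline{a(\bar\zeta)}$, so $a_1^2+a_2^2$ has no zeros. Hence $\varphi=\varphi_1+\ii\varphi_2$, where $\varphi_1,\varphi_2$ are quotients of short elements of $\Lambda$. Up to a factor of modulus one, their values are $(\varphi(\zeta)\pm\overline{\varphi(\bar\zeta)})/2$, so they are bounded by $|\omega|^{-7}$. Thus $\|\Omega\varphi_l\|\le4B\,2^{15t}$.

Apply Proposition \ref{division} to $\Omega\varphi_l$ with $u=w^{15}$. The result $r_l$ satisfies the bound for words, and $|r_l/\Omega-\varphi_l|\le2B|w|^{15}/|\Omega|=|\omega|^8/2$.
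\end{proof}

An \emph{approximate bit} for a subset of $Z$ is a word that differs from its indicator function by at most $|\omega|^7$. Boolean operations on approximate bits cost $O^*(N)$. Indeed, a complement $1-\varphi'$ or a product $\varphi'\varphi''$ is a function $\varphi$ within $3|\omega|^7$ of the required indicator, and a rounding of $3\varphi^2-2\varphi^3$ is again an approximate bit.

\begin{lemma}\label{sign}
Let $\varphi$ be a word whose real part has no zeros. Let $\epsilon=\pm1$ be the sign of $\re\varphi$, and $\vartheta=(\varphi-\epsilon)/(\varphi+\epsilon)$. If $1-|\vartheta|\ge\max\{|\omega|,\rho\}^6$ on $Z$, then an approximate bit for $\{\re\varphi>0\}$ can be computed within $O^*(N^{3/2})$ operations.
\end{lemma}

\begin{proof}
Repeatedly replace $\varphi$ by a rounding of
$$\frac12\Big(\varphi+\frac1\varphi\Big)=\epsilon\,\frac{1+\vartheta^2}{1-\vartheta^2}.$$
As long as $1-|\vartheta|\ge|\omega|^6$, the function $\varphi$ has no zeros and this expression is bounded by $2|\omega|^{-6}$. So Lemma \ref{round} applies. The exact step replaces $\vartheta$ by $\vartheta^2$. Since $|T+\epsilon|\ge1$ when $\epsilon\re T\ge0$, the rounded step gives
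$$|\vartheta_{\rm new}|\le|\vartheta|^2+4|\omega|^8.$$

At a point where $|\vartheta|\ge1/2$, this multiplies $1-|\vartheta|$ by at least $5/4$. Where $|\vartheta|\le1/2$, it gives $|\vartheta_{\rm new}|\le1/3$. So the hypothesis persists, and after $O(\log(1/\rho))=O(\sqrt N)$ steps we have $|\vartheta|\le1/3$ everywhere.

Next, $|\vartheta_{\rm new}|\le\max\{2|\vartheta|^2,8|\omega|^8\}$ and $|\omega|\ge2^{-O(N)}$. So $O(\log N)$ further steps give $|\vartheta|\le8|\omega|^8$, and hence $|\varphi-\epsilon|\le17|\omega|^8$. Return a rounding of $(1+\varphi)/2$.
\end{proof}

\begin{proposition}\label{large}
The sign vectors of the large real points can be listed, with multiplicities, within $O^*(N^{3/2})$ operations.
\end{proposition}

\begin{proof}
{\sc First step: the large points.} Starting from $1$, halve and round $\log(1/\rho)$ times. This gives a word $\tilde\rho$ with $|\tilde\rho-\rho|\le2|\omega|^8$. By the choice of $\rho$, we have $|\tilde\rho/\omega|\le1/3$ at large points and $|\omega/\tilde\rho|\le1/3$ at small points.

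So $(\omega-\tilde\rho)/(\omega+\tilde\rho)$ has positive real part exactly at the large points, and its function $\vartheta$ is bounded by $1/3$. Applied to a rounding of it, Lemma \ref{sign} gives an approximate bit $\iota$ for the large points.

\smallskip
{\sc Second step: reality and signs.} Put
$$\varphi_0=g_1\omega^4-\ii\omega,\qquad\varphi_j=g_j\omega^4+\ii\omega\quad(1\le j\le M).$$
At a real point, $\re\varphi_j$ has the sign of $g_j$ for $j\ge1$, and $\re\varphi_0=\re\varphi_1$. At a nonreal point, $|\im\omega|\ge2|\omega|^2$ while $|g_j\omega^4|\le|\omega|^3$, so $\re\varphi_0$ and $\re\varphi_1$ have opposite signs. In both cases $|\re\varphi_j|\ge|\omega|^5$ and $|\varphi_j|\le2|\omega|$.

Let $\varphi$ be a rounding of $\iota\varphi_j+1-\iota$. At small points it is within $3|\omega|^7$ of $1$. At large points it is within $3|\omega|^7$ of $\varphi_j$. There its real part has the sign of $\re\varphi_j$, and
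$$1-|\vartheta|\ge\frac{1-|\vartheta|^2}2=\frac{2|\re\varphi|}{|\varphi+\epsilon|^2}\ge\frac{|\omega|^5}4\ge|\omega|^6.$$
So Lemma \ref{sign} applies for every $j$. The $M+2$ approximate bits obtained so far tell whether a point is large and real and, if it is, give its sign vector.

\smallskip
{\sc Third step: reading the result.} Define $\nu:Z\to\{0,\dots,2^M\}$ as follows. At a large real point, $\nu-1$ is the sign vector read in binary. Elsewhere, $\nu=0$. Take a prime $\pi>\max\{D,2^M\}$ with $O(M+\log D)$ bits, and the least $\kappa$ with $\delta^\kappa>D$. For $l<\kappa$, let $\nu_l$ be the remainder of $\nu^{\delta^l}$ modulo $\pi$.

A Boolean circuit of size $(M+\log D)^{O(1)}$ computes the binary digits of the $\nu_l$ from the $M+2$ bits. Run it on the approximate bits and add up the digits with their weights. This gives functions within $2\pi2^{-7h}$ of the $\nu_l$. Since $\nu_l(\bar\zeta)=\nu_l(\zeta)$, their first components have the same property. Multiply these by $2^{7h}$ and apply Proposition \ref{division} with $u=1$. We get short $u_l\in\Lambda$ with $|2^{-7h}u_l-\nu_l|\le2^{-4h}$.

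For $\alpha\in\{0,\dots,\delta-1\}^\kappa$, the integer $\Tr(u^\alpha)$ has $O(\kappa\delta h)$ bits. Lemma \ref{ku} computes all these integers within $O^*(N)$ operations. By the choice of $h$,
$$\Big|2^{-7h\sum_l\alpha_l}\Tr(u^\alpha)-\Tr\Big(\prod_l\nu_l^{\alpha_l}\Big)\Big|\le D\kappa\delta\,\pi^{\kappa\delta}2^{-4h}<\frac12.$$
Rounding to the nearest integer, we obtain $\Tr(\nu^j)\bmod\pi$ for all $j\le D$. These power sums give $\prod_\zeta(T-\nu(\zeta))\in\mathbb F_\pi[T]$. Its roots and their multiplicities are found with high probability within $O^*(D)$ operations \cite[Chapter 14]{vzG}. The nonzero roots form the required list.
\end{proof}

\subsection{Complexity}

\begin{theorem}\label{core}
Fix $\eps>0$. For a monic system $F$ and elements $g_1,\dots,g_M$ as in Section \ref{general}, consider the simple real solutions at which no $g_j$ vanishes. Their sign vectors can be listed with multiplicities, with probability at least $3/4$, within
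$$n^{O(n)}M^{O(1)}(e^n\tau)^{1+\eps}\min\{(e^n\tau)^{1/2},e^n\}$$
bit operations.
\end{theorem}

\begin{proof}
Expanding $J$ and reducing $v$ modulo $F$ costs $O^*(N)$. Lemma \ref{omega} and Propositions \ref{small} and \ref{large} then solve the problem within $O^*(N\min\{N^{1/2},D\})$ operations. We have $(\log N)^{O(n)}\le n^{O(n)}N^\eta$ and $N\le n^{O(n)}M(e^n\tau)^{1+O(\eta)}$. Take for $\eta$ a small multiple of $\eps$.
\end{proof}

\section{Sign conditions over arbitrary polynomials}\label{arbitrary}

An arbitrary family calls for a limit process. We can afford neither a long power series nor a tiny numerical value for the parameter. Instead, we obtain the behaviour at the limit from a signed count of points away from it.

\subsection{Systems for deformations}

\begin{defn}
A \emph{deformation} is a system
$$E_i=s^3(z_i^{7e_i}-a_i)+\phi_i(s,z),\qquad1\le i\le n+1,$$
where $a\in\Z^{n+1}$ and each $\phi_i\in\Z[s,z]$ has weight at most $4e$ and degree at most $1$ in $s$. Its \emph{curve} is $\cC=\{(s,z)\in\R^{n+2}\mid s>0,\ E=0\}$. It is \emph{regular} if $\partial E/\partial(s,z)$ has rank $n+1$ on $\cC$.
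\end{defn}

We write $H=\det(\partial E/\partial z)$ and $\xi(g)=\det\big(\partial(g,E)/\partial(s,z)\big)$. For a regular deformation, $\xi$ is a nowhere vanishing tangent vector field on the smooth curve $\cC$, and $\xi(s)=H$.

The term $s^3z_i^{7e_i}$ has larger weight than the other terms of $E_i$. So the fibres of $s$ on $\cC$ are finite. For the same reason, $R=\max\{1,|z_1|^{e_1},\dots,|z_{n+1}|^{e_{n+1}}\}$ satisfies $R^7=O(R^4)$ on $\cC\cap\{s\ge s_0\}$, for any $s_0>0$. Thus $z$ is bounded on this set.

Near $s=0$, the curve is a finite union of graphs of Puiseux series $z(s)$; see \cite{BCR}. We call their germs the \emph{branches}. The sign and the order in $s$ of a polynomial along a branch are well defined. We will use an elementary fact about a convergent real Puiseux series $W$:
\begin{equation}\label{puiseux}
sW'\hbox{ is bounded}\iff W\hbox{ is bounded}\iff sW'\to0\qquad(s\to0^+).
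\end{equation}

\begin{lemma}\label{generic}
Fix $\phi_1,\dots,\phi_{n+1}$. For $a$ outside two thin sets, the deformation is regular and $H$ has order at most $3n+4$ along every bounded branch.
\end{lemma}

\begin{proof}
Regularity fails only if $a$ is a critical value of the map $(s,z)\mapsto(z_i^{7e_i}+s^{-3}\phi_i)_i$ on $\{s>0\}$. By Sard's theorem, these values form a thin set.

Consider next the set of $a\in\R^{n+1}$ such that
$$\exists R\ \forall s_0>0\ \exists(s,z):\quad0<s<s_0,\quad|z|^2\le R,\quad E=0,\quad|H|\le s^{3n+4}.$$
It suffices to show that it has empty interior. Otherwise it contains a point $a$ whose coordinates are algebraically independent over $\Q$. For this $a$ there is a bounded branch $z(s)$ along which $H$ has order at least $3n+4$.

Extend the derivations $\partial/\partial a_j$ from $\Q(a)$ to $\R$, and let them act on the coefficients of formal Puiseux series. Applying them to $E(s,z(s))=0$ gives
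$$\frac{\partial E}{\partial z}\cdot\frac{\partial z}{\partial a}=s^3I.$$
The entries of the second matrix have nonnegative order. So $H$ has order at most $3n+3$, a contradiction.
\end{proof}

A \emph{test list} is a list $g_1=H$, $g_2=-H$, $g_3,\dots,g_M$ in $\Z[s,z]$, of weight at most $k_0e$ and of degree at most $k_0$ in $s$. For positive integers $c_j$, put
$$\tilde g_j=g_j-c_js^{k_0}-s^{k_0+1}.$$
These polynomials have three properties on $\cC$. First, $\tilde g_j>0$ implies $g_j>0$. Second, $\tilde g_j$ has the sign of $g_j$ along any branch on which $g_j$ has order less than $k_0$. Third, $\tilde g_j<0$ for large $s$.

The \emph{type} of a point or of a branch is the vector of the signs of $\tilde g_1,\dots,\tilde g_M$ on it. A type $\varsigma\in\{+,-\}^M$ is \emph{oriented} if $\varsigma_1=+$ or $\varsigma_2=+$.

\begin{proposition}\label{branches}
Let a regular deformation and a test list be given, with norms at most $2^\tau$, and let $\lambda\ge2$. With probability at least $1-2^{-\lambda}$, one can choose the $c_j$ so that no $\tilde g_j$ vanishes along a branch, and list the oriented types of the branches with multiplicities. The cost is $\lambda^{O(1)}$ times the bound in Theorem \ref{core}.
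\end{proposition}

\begin{proof}
Choose $c_1,c_2,\dots$ in turn. The zeros of $\tilde g_j$ on $\cC$ are the points where $g_js^{-k_0}-s$ equals $c_j$. We require that $c_j$ is not a critical value of this function on $\cC$, nor its value at a zero of $\tilde g_i$ for any $i<j$. Inductively, these are $j$ finite, thin sets. By Lemma \ref{thin}, random integers of $O(\lambda+\log M)+n^{O(1)}\log e$ bits suffice. Then each $\tilde g_j$ has finitely many zeros on $\cC$, we have $\xi(\tilde g_j)\ne0$ at each of them, and no two of the $\tilde g_j$ share a zero.

For each $j$, the list $(-s^{k_0}\tilde g_j,\,s^4E_1,\dots,s^4E_{n+1})$ is a monic system. Its simple real solutions with $s>0$ are the zeros of $\tilde g_j$ on $\cC$. Apply Theorem \ref{core} to it and to the elements
$$s,\qquad s^{2k_0}\xi(\tilde g_j),\qquad s^{k_0}\tilde g_i\quad(i\ne j)$$
of $\cR$, none of which vanishes at these zeros. Repeat $O(\lambda+\log M)$ times and take the majority answer. Orient $\cC$ by $\xi$. The signs obtained at a zero give the type of the curve just before it and just after it. So for every type $\varsigma$ we know the number $I_\varsigma$ of zeros at which the curve enters that type, and the number $O_\varsigma$ at which it leaves it.

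Let $\varsigma$ be oriented. The points of type $\varsigma$ form finitely many circles and open arcs, on which $s$ is bounded. Since $\cC\cap\{s_0\le s\le s_1\}$ is compact for $0<s_0<s_1$, each end of an arc is either a zero of some $\tilde g_j$ or a branch. A branch is an initial end if $H=\xi(s)>0$ along it, and a final end if $H<0$. The sign of $H$ is the same on all branches of type $\varsigma$. Every arc has one initial and one final end. Hence the number of branches of type $\varsigma$ is $|I_\varsigma-O_\varsigma|$.
\end{proof}

\subsection{Geometric properties}

Let $f_1,\dots,f_m\in\Z[x]$ have degrees at most $d$, and take $e=4d+1$. Put
$$\psi_i=f_i^2(yf_i^2-1),\qquad\cT=\{z\in\R^{n+1}\mid\psi_1\ge0,\dots,\psi_m\ge0\}.$$
Each $\psi_i$ has weight at most $2e$. On $\cT$, either $f_i=0$ or $yf_i^2\ge1$. So the signs of the $f_i$ are locally constant on the closed set $\cT$. Let $\cT_\sigma$ be the part of $\cT$ where the sign condition $\sigma$ holds. Taking $y$ large, we see that $\sigma$ is feasible exactly when $\cT_\sigma\ne\emptyset$.

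For $a\in\Z^{n+1}$, positive integers $b_1,\dots,b_m$, and $S\subset\{1,\dots,m\}$, define
$$\Phi=\sum_{i=1}^{n+1}\Big(\frac{z_i^{7e_i+1}}{7e_i+1}-a_iz_i\Big),\qquad
\Psi_S=\sum_{i\in S}(\psi_i+b_is)^2,\qquad W_S=\Phi+\frac{\Psi_S}{s^3}.$$
The exponents $7e_i+1$ are even, so $\Phi\to+\infty$ as $|z|\to\infty$. The system $E_S=s^3\nabla_zW_S$ is a deformation. Its test list consists of
\begin{gather*}
H,\qquad-H,\qquad\Theta=s^6-\Big(s\frac{\partial\Psi_S}{\partial s}-3\Psi_S\Big)^2,\\
\psi_i+2b_is,\qquad2yf_i^2-1,\qquad f_i\qquad(1\le i\le m).
\end{gather*}

A type is \emph{admissible} if it is oriented and its entries for $\Theta$ and for all the $\psi_i+2b_is$ are $+$. It \emph{encodes} the following sign condition $\sigma$. If the entry for $2yf_i^2-1$ is $-$, then $\sigma_i$ is ``$=$''. Otherwise $\sigma_i$ is given by the entry for $f_i$.

We impose two conditions on the parameters.
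\begin{itemize}
\item[(G1)] If $\#S=n+3$, the vector $(b_i)_{i\in S}$ is not in the closure of $\{(-\psi_i(z)/s)_{i\in S}\mid z\in\R^{n+1},\ s>0\}$.
\item[(G2)] If $\#S\le n+2$, the conclusion of Lemma \ref{generic} holds for $E_S$.
\end{itemize}
The closure in (G1) has dimension at most $n+2$, so it is a thin subset of $\R^{n+3}$.

\begin{proposition}\label{geometry}
Assume \textup{(G1)} and \textup{(G2)}, and choose the $c_j$ as in Proposition \ref{branches}. A sign condition $\sigma$ is feasible if and only if, for some $S$ with $\#S\le n+2$, a branch of $E_S$ has an admissible type that encodes $\sigma$.
\end{proposition}

\begin{proof}
Along a branch of $E_S$, put $W(s)=W_S(s,z(s))$. Since $\nabla_zW_S=0$ there, we have $W'=\partial W_S/\partial s$, and so
\begin{equation}\label{theta}
\Theta=s^6\big(1-(sW')^2\big).
\end{equation}

Suppose the type of the branch is admissible. By (\ref{theta}) and (\ref{puiseux}), $W$ is bounded. As $\Phi\le W$, the branch is bounded and tends to a point $z^*$. The inequalities $\psi_i+2b_is>0$ give $z^*\in\cT$. At $z^*$, either $f_i=0$ and $2yf_i^2-1=-1$, or $f_i\ne0$ and $2yf_i^2-1\ge1$. So the polynomials whose entries are read have order zero along the branch. The type therefore encodes the sign condition at $z^*$, which is feasible.

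Conversely, suppose $\cT_\sigma\ne\emptyset$. Let $\Phi^*$ be the minimum of $\Phi$ on $\cT_\sigma$, and let $Y$ be the compact set where it is attained. Take a compact neighbourhood $U$ of $Y$ with $U\cap\cT\subset\cT_\sigma$. For $s>0$, let $z_s$ minimize over $U$ the $C^1$ function
$$\Phi+s^{-3}\sum_{i=1}^m\min\{\psi_i+b_is,0\}^2.$$
This function equals $\Phi$ on $\cT$, so its minimum is at most $\Phi^*$. It follows that
\begin{equation}\label{penalty}
\min\{\psi_i(z_s)+b_is,0\}=O(s^{3/2}).
\end{equation}
Thus every limit point of $z_s$ as $s\to0$ lies in $U\cap\cT$ and has $\Phi\le\Phi^*$, so it lies in $Y$. For small $s$, the point $z_s$ is then interior to $U$, and is a critical point.

Choose a sequence of values $s\to0$ along which $z_s$ converges and the set $S=\{i\mid\psi_i(z_s)+b_is<0\}$ is constant. Along it, $E_S(s,z_s)=0$ and $W_S(s,z_s)\le\Phi^*$. By (\ref{penalty}), $-\psi_i(z_s)/s\to b_i$ for $i\in S$, so (G1) gives $\#S\le n+2$.

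Some branch of $E_S$ contains infinitely many of these points. It tends to a point of $Y$, and $W$ is bounded along it. By (\ref{theta}) and (\ref{puiseux}), $\Theta$ is positive of order $6$ along this branch. By (\ref{penalty}), each $\psi_i+2b_is$ is at least $b_is/2$, so it is positive of order at most $1$. By (G2), $H$ has order at most $3n+4$. All these orders are less than $k_0$, so the type of the branch is admissible. By the first part of the proof, it encodes $\sigma$.
\end{proof}

\subsection{Main algorithm}

\begin{algor}\label{algo}\rm\mbox{}

\smallskip
\noindent\emph{Input}: Polynomials $f_1,\dots,f_m\in\Z[x_1,\dots,x_n]$ of degrees at most $d$.

\noindent\emph{Output}: The list of all feasible sign conditions over $f_1,\dots,f_m$.

\noindent\emph{Procedure}:
\begin{enumerate}
\item Choose $b_1,\dots,b_m$, and then $a_1,\dots,a_{n+1}$, at random among the positive integers of $n^{O(1)}\log(2md)$ bits.
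\item For every $S\subset\{1,\dots,m\}$ with $0\le\#S\le n+2$, list the oriented types of the branches of $E_S$ by Proposition \ref{branches}.
\item Return the sign conditions encoded by the admissible types found.
\end{enumerate}
\end{algor}

\begin{theorem}\label{main}
Fix $\eps>0$. If the coefficients of the input have at most $\tau$ bits, Algorithm \ref{algo} returns the list of all feasible sign conditions, with probability at least $3/4$, within
$$n^{O(n)}\,m^{n+O(1)}\,(d^n\tau)^{1+\eps}\min\{(d^n\tau)^{1/2},d^n\}$$
bit operations.
\end{theorem}

\begin{proof}
Conditions (G1) and (G2) ask that $b$, and then $a$, avoid $O((m+1)^{n+3})$ thin sets. By Lemma \ref{thin}, the first step achieves this with probability at least $7/8$. The second step treats at most $(m+1)^{n+2}$ sets $S$. With $\lambda=O(n\log(2m))$, all the calls to Proposition \ref{branches} succeed with probability at least $7/8$. The output is then correct by Proposition \ref{geometry}.

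In each call, $e=4d+1$ and $M=3m+3$, and the logarithms of the norms are at most $n^{O(1)}(\tau+\log(2md))$. By (\ref{kron}), the polynomials involved, determinants included, can be expanded within $n^{O(n)}m^{O(1)}(d^n\tau)^{1+\eps}$ operations. The bound follows from Theorem \ref{core}, used with a smaller $\eps$.
\end{proof}

\section{Some particular cases}

\subsection{Square systems}

In the next statement, the complex solution set may have components of any dimension.

\begin{theorem}\label{square}
Fix $\eps>0$. Let $f_1,\dots,f_n\in\Z[x_1,\dots,x_n]$ have degrees at most $d$ and coefficients of at most $\tau$ bits. The number of their nonsingular common real zeros can be computed, with probability at least $3/4$, within
$$n^{O(n)}(d^n\tau)^{1+\eps}\min\{(d^n\tau)^{1/2},d^n\}$$
bit operations.
\end{theorem}

\begin{proof}
Let $G=\det(\partial f/\partial x)$ and $e=nd+1$. Take $\phi_i=f_i$ for $i\le n$ and $\phi_{n+1}=yG-1$. The real zeros of $\phi$ correspond bijectively to the points to be counted, and $\det(\partial\phi/\partial z)=G^2>0$ at each of them.

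By Lemmas \ref{generic} and \ref{thin}, a random $a$ gives a regular deformation with probability at least $7/8$. Use the test list $H$, $-H$ and
$$g_3=H^2-s^2\,\xi(|z|^2)^2.$$
Along a branch, $g_3=H^2(1-(sW')^2)$, where $W=|z(s)|^2$.

By the implicit function theorem, each real zero of $\phi$ is the limit of exactly one branch, and $H$ and $g_3$ have positive limits along it. Conversely, a branch with $g_3>0$ is bounded by (\ref{puiseux}), so it tends to a real zero of $\phi$. The required number is thus the number of branches whose type has $\varsigma_1=\varsigma_3=+$. Proposition \ref{branches} computes it.
\end{proof}

\subsection{A fixed number of variables}

For fixed $n$, a dense polynomial takes $\Theta(d^n\tau)$ bits. Theorem \ref{main} with $m=1$ decides whether it has a real zero, and whether it is nonnegative on $\R^n$, in time bounded by the power $3/2+\eps$ of this size.

For $n=2$ and fixed $m$, both theorems give
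$$O\big(\min\{d^{3+\eps}\tau^{3/2+\eps},\ d^{4+\eps}\tau^{1+\eps}\}\big)$$
bit operations. The algorithms in \cite{MSW,KS} for bivariate systems take $d^6+d^5\tau$ operations up to logarithmic factors; they also isolate the solutions, and their answers are certified.

The input size gives the lower bound $1$ for the exponent of $d^n\tau$. We do not know whether $3/2$ can be lowered to $1$ in every fixed dimension.

\begin{thebibliography}{99}\small

\bibitem{BGHM} B.~Bank, M.~Giusti, J.~Heintz, and G.~M. Mbakop. Polar varieties and efficient real elimination. \emph{Math. Z.}, 238:115--144, 2001.

\bibitem{BPR96} S.~Basu, R.~Pollack, and M.-F. Roy. On the combinatorial and algebraic complexity of quantifier elimination. \emph{J. ACM}, 43:1002--1045, 1996.

\bibitem{BHKS} K.~Belabas, M.~van Hoeij, J.~Kl\"uners, and A.~Steel. Factoring polynomials over global fields. \emph{J. Th\'eor. Nombres Bordeaux}, 21, 2009.

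\bibitem{BGS} J.~Berthomieu, E.~Gillot, and M.~Safey El~Din. Computing points in connected components defined by a real inequation: algorithms, complexity and implementations, Part I. arXiv:2605.18110, 2026.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy. \emph{Real algebraic geometry}. Springer, 1998.

\bibitem{BLS} A.~Bostan, G.~Lecerf, and \'E.~Schost. Tellegen's principle into practice. In \emph{Proc. ISSAC}, 2003.

\bibitem{CDS} E.~Cattani, A.~Dickenstein, and B.~Sturmfels. Computing multidimensional residues. In \emph{Algorithms in algebraic geometry and applications}, Progr. Math. 143. Birkh\"auser, 1996.

\bibitem{Collins} G.~E. Collins. Quantifier elimination for real closed fields by cylindrical algebraic decomposition. In \emph{Lecture Notes in Comput. Sci.} 33, pages 134--183. Springer, 1975.

\bibitem{EGGSS} J.~Elliott, M.~Giesbrecht, E.~Gillot, M.~Safey El~Din, and \'E.~Schost. Refined bit complexity for the computation of at least one point per connected component of a smooth complete intersection real algebraic set. arXiv:2508.20607, 2025.

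\bibitem{EGS} J.~Elliott, M.~Giesbrecht, and \'E.~Schost. Bit complexity for computing one point in each connected component of a smooth real algebraic set. \emph{J. Symbolic Comput.}, 116:72--97, 2023.

\bibitem{EMT} I.~Z. Emiris, B.~Mourrain, and E.~Tsigaridas. The DMM bound: multivariate (aggregate) separation bounds. In \emph{Proc. ISSAC}, 2010.

\bibitem{vzG} J.~von zur Gathen and J.~Gerhard. \emph{Modern computer algebra}. Cambridge University Press, 3rd edition, 2013.

\bibitem{GV} D.~Yu. Grigor'ev and N.~N. Vorobjov. Solving systems of polynomial inequalities in subexponential time. \emph{J. Symbolic Comput.}, 5:37--64, 1988.

\bibitem{HL} J.~van der Hoeven and G.~Lecerf. On the complexity exponent of polynomial system solving. \emph{Found. Comput. Math.}, 21, 2021.

\bibitem{JPS} G.~Jeronimo, D.~Perrucci, and J.~Sabia. On sign conditions over real multivariate polynomials. arXiv:0801.0586, 2008.

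\bibitem{KU} K.~S. Kedlaya and C.~Umans. Fast polynomial factorization and modular composition. \emph{SIAM J. Comput.}, 40:1767--1802, 2011.

\bibitem{KS} A.~Kobel and M.~Sagraloff. On the complexity of computing with planar algebraic curves. \emph{J. Complexity}, 31, 2015.

\bibitem{MSW} K.~Mehlhorn, M.~Sagraloff, and P.~Wang. From approximate factorization to root isolation with application to cylindrical algebraic decomposition. arXiv:1301.4870; \emph{J. Symbolic Comput.}, 66, 2015.

\bibitem{MS} E.~Mehrabi and \'E.~Schost. A softly optimal Monte Carlo algorithm for solving bivariate polynomial systems over the integers. \emph{J. Complexity}, 34, 2016.

\bibitem{Meiburg} A.~Meiburg. $\exists\R\subseteq\mathsf{CH}$. arXiv:2610.10514, 2026.

\bibitem{Mont} P.~L. Montgomery. Modular multiplication without trial division. \emph{Math. Comp.}, 44:519--521, 1985.

\bibitem{Pan} V.~Y. Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. \emph{J. Symbolic Comput.}, 33:701--733, 2002.

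\bibitem{Renegar} J.~Renegar. On the computational complexity and geometry of the first-order theory of the reals. I, II, III. \emph{J. Symbolic Comput.}, 13:255--352, 1992.

\bibitem{Roberts} J.~D. Roberts. Linear model reduction and solution of the algebraic Riccati equation by use of the sign function. \emph{Internat. J. Control}, 32, 1980.

\bibitem{SS} M.~Safey El~Din and \'E.~Schost. Polar varieties and computation of one point in each connected component of a smooth real algebraic set. In \emph{Proc. ISSAC}, pages 224--231, 2003.

\bibitem{Shoup} V.~Shoup. Fast construction of irreducible polynomials over finite fields. \emph{J. Symbolic Comput.}, 17, 1994.

\bibitem{Stor} A.~Storjohann. The shifted number system for fast linear algebra on integer matrices. \emph{J. Complexity}, 21, 2005.

\bibitem{Szaf} Z.~Szafraniec. On the number of branches of a 1-dimensional semianalytic set. \emph{Kodai Math. J.}, 11, 1988.

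\bibitem{Tarski} A.~Tarski. \emph{A decision method for elementary algebra and geometry}. University of California Press, 1951.

\bibitem{Villard} G.~Villard. Elimination ideal and bivariate resultant over finite fields. arXiv:2302.08891, 2023.

\end{thebibliography}

\end{document}
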